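\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\seq}{\subseteq}
\newcommand{\tH}{\widetilde H}
\renewcommand{\emptyset}{\varnothing}

\title{All algebraic numbers occur as exponents of $(k,L)$-systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $m(n,k,L)$ be the largest number of $k$-subsets of an $n$-set whose pairwise intersection sizes all lie in $L$. Kupavskii and Terekhov expressed the growth exponent of this function as a supremum of rational numbers indexed by almost entropic matroids, and conjectured that the supremum is attained.

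We prove that for every real algebraic number $\alpha\ge1$ there is a pair $(k,L)$ with $m(n,k,L)=\Theta(n^\alpha)$. This disproves the conjecture and extends Frankl's theorem on rational exponents. We also show that the extremal function of any closure system can be recovered, up to a constant factor, from that of a pair $(k,L)$ of rank three. Consequently, it is undecidable whether the exponent of a pair equals a given rational number.
\end{abstract}

\section{Introduction}

Write $[n]=\{1,\ldots,n\}$. Throughout, $n$ tends to infinity and all other parameters are fixed. We are concerned with the possible orders of growth of the following function, which goes back to Deza, Erd\H{o}s and Frankl~\cite{DEF}.

\begin{definition}
Let $k\ge1$ and $L\seq\{0,\ldots,k-1\}$. A \emph{$(k,L)$-system} is a family of $k$-sets in which the intersection of any two distinct members has size in $L$. The largest size of such a family of subsets of $[n]$ is $m(n,k,L)$.
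\end{definition}

Frankl~\cite{Frankl} proved that for every rational $\alpha\ge1$ some pair $(k,L)$ has $m(n,k,L)=\Theta(n^\alpha)$. To our knowledge, every exponent determined so far is rational. The main tool for upper bounds is F\"uredi's reduction to a partite problem.

\begin{definition}
A \emph{closure system} on a finite set $U$ is a family $\mc M\seq2^U$ that contains $U$ and is closed under intersections. Its \emph{rank} $\rk(\mc M)$ is the least size of a set lying in no member other than $U$. An \emph{$\mc M$-system} is a family $\mc F\seq[n]^U$ in which the set of coordinates where any two vectors agree belongs to $\mc M$. Its largest possible size is $m(n,\mc M)$.
\end{definition}

Call a closure system on $[k]$ \emph{admissible} for $(k,L)$ if all its proper members have size in $L$. The largest rank of an admissible system is denoted by $\rk(k,L)$.

\begin{theorem}[F\"uredi~\cite{Furedi}; see {\cite[Theorem 1.1]{KT}}]\label{thm:furedi}
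We have $m(n,k,L)=\Theta(\max_{\mc N}m(n,\mc N))$, where $\mc N$ runs over the closure systems admissible for $(k,L)$.
\end{theorem}

Kupavskii and Terekhov recently described the exponent of every closure system. A matroid is \emph{almost entropic} if its rank function is a limit of entropy functions of random vectors. Below, $\operatorname{frk}_N(\mc M)$ is the folding rank of~\cite{KT}. We need only know that it is a positive integer or $+\infty$.

\begin{theorem}[{\cite[Theorem 1.2 and Corollary 1.3]{KT}}]\label{thm:KT}
For every closure system $\mc M$ we have $m(n,\mc M)=n^{\alpha(\mc M)+o(1)}$, where
\begin{equation}\label{eq:KT}
\alpha(\mc M)=\sup\left\{\frac{\rk(N)}{\operatorname{frk}_N(\mc M)}: N\text{ is an almost entropic matroid}\right\}.
\end{equation}
Hence $m(n,k,L)=n^{\alpha(k,L)+o(1)}$, where $\alpha(k,L)$ is the largest $\alpha(\mc N)$ over admissible $\mc N$.
\end{theorem}

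This theorem leaves two questions. The first is which numbers \eqref{eq:KT} can produce. Kupavskii and Terekhov conjectured that the supremum is always attained~\cite[Conjecture 11.1]{KT}, which would make all exponents rational. The second is how much of the complexity of \eqref{eq:KT} is present in the original problem. A pair $(k,L)$ prescribes only the sizes of the closed sets, and the maximum over all admissible systems might hide the complicated ones. For instance, the undecidability result of~\cite{KT} concerns closure systems only.

Two later papers show that pairs behave worse than was expected. Shimizu and Tokushige~\cite{ST} used non-Shannon inequalities to find pairs whose exponent is below the linear programming bound of~\cite{KT}. Tokushige~\cite{Tok} constructed pairs of rank $2j$ and exponent $4j/3$, disproving a conjecture of F\"uredi. Neither paper gives an irrational exponent or a general converse to Theorem~\ref{thm:furedi}.

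Our main result addresses the first question.

\begin{theorem}\label{thm:main}
For every real algebraic number $\alpha\ge1$ there are $k$ and $L$ such that
\[
m(n,k,L)=\Theta(n^\alpha).
\]
\end{theorem}

For the second question we prove a converse to Theorem~\ref{thm:furedi}. It preserves the order of magnitude, and not only the exponent. Put
\[
\nu_{\mc M}(n)=\min\{x\ge 1: m(x,\mc M)\ge n\}.
\]

\begin{theorem}\label{thm:reduction}
From any closure system $\mc M$ with $\alpha(\mc M)>2$ one can compute a pair $(k,L)$ with $\rk(k,L)=3$ and
\[
m(n,k,L)=\Theta\!\left(\frac{n^3}{\nu_{\mc M}(n)^2}\right).
\]
In particular, $\alpha(k,L)=3-2/\alpha(\mc M)$.
\end{theorem}

The hypothesis $\alpha(\mc M)>2$ is harmless, since adding an unconstrained coordinate multiplies $m(n,\mc M)$ by $n$. The two theorems have the following consequences.
\begin{itemize}
\item The supremum in \eqref{eq:KT} cannot be replaced by a maximum, so Conjectures 11.1 and 11.2 of~\cite{KT} are false; see Corollary~\ref{cor:sup}.
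\item Every real algebraic number $\alpha\ge1$ is the optimum of a linear program with rational data over the cone of almost entropic vectors; see Corollary~\ref{cor:sup}.
\item No algorithm decides whether $\alpha(k,L)$ equals a given rational number, even for pairs of rank three; see Corollary~\ref{cor:undecidable}.
\item The $o(1)$ in Theorem~\ref{thm:KT} can be replaced by a constant factor for all closure systems if and only if this is possible for all pairs of rank three; see Corollary~\ref{cor:theta}.
\end{itemize}

\paragraph{Proof method}
Let $\gamma\in(0,1)$ be a root of an irreducible polynomial $\sum a_i\zeta^i$ whose other roots lie outside the closed unit disc. Every bounded solution of the recurrence $\sum_i a_ir_{j+i}=0$ is then a multiple of $\gamma^j$. We impose this recurrence, by finitely many functional dependencies, on the ranks $r_j$ of the powers of an operator. An arbitrary system has no linear structure, so in the upper bound the ranks are replaced by conditional entropies along an infinite Markov chain. The error in the $j$th equation grows linearly in $j$, while its weight decays exponentially. This gives a tight inequality with the irrational coefficient $\gamma$.

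The chain is an iteration of the copy construction of Zhang and Yeung~\cite{ZY}, which Mat\'u\v{s}~\cite{Matus} iterated to get infinitely many information inequalities. Operators have been encoded by rank conditions in the work of K\"uhne and Yashfe~\cite{KY}, and recently by Sun~\cite{Sun}, who iterates an operator to show that linear rank cones are not polyhedral. Our use of one coordinate for each $d$-subset of a set of coordinates comes from Frankl~\cite{Frankl}. Counting cores modulo an integer, as in Section~\ref{sec:reduction}, also appears in~\cite{Tok}.

\paragraph{Proof structure}
We first realize every irrational algebraic number greater than $2$ by a closure system (Theorem~\ref{thm:closure}). Theorem~\ref{thm:reduction} then gives pairs with exponents in $(2,3)$. The operations $\alpha\mapsto\alpha+1$ and $\alpha\mapsto2-1/\alpha$ give the remaining ones.

\paragraph{Paper structure}
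Section~\ref{sec:prelim} contains preliminaries. Section~\ref{sec:reduction} proves Theorem~\ref{thm:reduction}, and Section~\ref{sec:operations} gives the two operations. Sections~\ref{sec:upper} and~\ref{sec:lower} prove the inequality and the matching construction, which are combined in Section~\ref{sec:algebraic}. Section~\ref{sec:computability} treats computability, and Section~\ref{sec:discussion} lists open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Closure systems}

Members of a closure system are called \emph{closed}. We write $\cl(A)$ for the smallest closed set containing $A$, and $A+v$ for $A\cup\{v\}$. The projection to the coordinates in $A$ is $\pi_A$. On an $\mc M$-system, $\pi_A$ determines $\pi_{\cl(A)}$. Hence $m(n,\mc M)\le n^{\rk(\mc M)}$. We also use the following facts from~\cite[Proposition 3.2 and Theorem 3.3]{KT}; the first is due to R\"odl and Tengan~\cite{RT}:
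\begin{equation}\label{eq:product}
m(ab,\mc M)\ge m(a,\mc M)\,m(b,\mc M),\qquad m(n,\mc M)\le n^{\alpha(\mc M)}.
\end{equation}

A \emph{rule} on $U$ is an expression $A\to B$ with $A,B\seq U$, and $A\leftrightarrow B$ stands for the two rules $A\to B$ and $B\to A$. A family of vectors \emph{obeys} $A\to B$ if $\pi_A$ determines $\pi_B$ on it. Given a list of rules, the sets $S$ such that $A\seq S$ implies $B\seq S$ for every rule form a closure system $\mc M$. The $\mc M$-systems are exactly the families that obey all the rules.

\begin{lemma}\label{lem:mod}
Let $\mc N$ be a closure system on $V$ and let $q\ge2$.
\begin{enumerate}
\item[(a)] If a nonempty family $\mc A\seq\mc N$ is closed under intersections and all its members have size $c$ modulo $q$, then so does $\bigcup\mc A$.
\item[(b)] If $B$ is closed and $|B|\not\equiv|V|\pmod q$, then $|\cl(B+v)|\not\equiv|B|\pmod q$ for some $v$.
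\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is inclusion--exclusion. For (b), take a minimal closed set $C\supseteq B$ with $|C|\not\equiv|B|$. By (a), the closed sets $A$ with $B\seq A\subsetneq C$ do not cover $C$. Any uncovered $v\in C$ has $\cl(B+v)=C$.
\end{proof}

\subsection{Entropy}

All random variables have finite support, and logarithms are to base $2$. For a random vector indexed by $U$ and for $A\seq U$, we write $H(A)$ for the entropy of the coordinates in $A$. A random vector obeys a rule if its support does.

We use Shearer's inequality~\cite{CGFS}: if $A_1,\ldots,A_r\seq U$ cover every element of $U$ at least $c$ times, then $\sum_iH(A_i)\ge cH(U)$. We also use that if each random variable $B_i$ is a function of a random variable $A_i$, then
\begin{equation}\label{eq:corr}
\sum_{i}H(B_i)-H(B_1,\ldots,B_r)\le\sum_{i}H(A_i)-H(A_1,\ldots,A_r).
\end{equation}
This is a rearrangement of $H(A_1,\ldots,A_r)\le H(B_1,\ldots,B_r)+\sum_iH(A_i\mid B_i)$. Both inequalities remain true when every entropy is conditioned on a further variable.

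\subsection{Nilpotent operators}

The next lemma follows from the classical interlacing of Jordan types under perturbations of rank one; see~\cite{Thompson}. We give a direct proof.

\begin{lemma}\label{lem:nilpotent}
Let $\theta,\theta'$ be nilpotent operators on finite-dimensional $\F_2$-spaces $P,Q$, and let $c$ be an integer with $|\rk\theta^j-\rk\theta'^j|\le c$ for all $j\ge0$. Then there is a linear map $\psi:P\to Q$ with $\dim\ker\psi\le c$ and $\rk(\psi\theta-\theta'\psi)\le8c$.
\end{lemma}
\begin{proof}
Call two operators \emph{$r$-close} if a conjugate of one differs from the other by an operator of rank at most $r$. Write $J_\tau$ for the nilpotent operator whose Jordan type is the partition $\tau$. Clearly $J_a\oplus J_b$ is $1$-close to $J_{a+b}$.

Suppose that $\tau_1\ge\mu_1\ge\tau_2\ge\cdots\ge\mu_{m-1}\ge\tau_m=0$, and put $r=|\tau|-|\mu|$. We claim that $J=J_\tau$ is $1$-close to $J_\mu\oplus J_r$. Let $e_i$ generate the $i$th Jordan block, so that $e_m=0$, and put $f_i=J^{\tau_i-\mu_i}e_i-e_{i+1}$ for $i<m$. Then $J^{\mu_i}f_i=0$, so the $f_i$ generate an invariant subspace $N$ of dimension at most $|\mu|$. The quotient by $N$ is generated by $e_1$, and in it $J^re_1=e_m=0$, so it has dimension at most $r$. Both bounds must be equalities. Thus $J$ acts on $N$ as $J_\mu$, and $e_1,\ldots,J^{r-1}e_1$ is a basis of a complement. Redefining $J$ to be zero on the last of these vectors proves the claim.

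Now let $\tau,\tau'$ be the Jordan types of $\theta,\theta'$, and let $\mu$ be the intersection of their Young diagrams. The $j$th column of $\tau$ has height $\rk\theta^{j-1}-\rk\theta^j$, so corresponding columns of $\tau$ and $\tau'$ differ by at most $2c$. We can pass from $\tau$ to $\mu$ in at most $2c$ steps, each of which shortens by one every column that is still too long. The claim applies to each step. After merging the split-off blocks, we find that $\theta$ is $4c$-close to $J_\mu\oplus J_{|\tau|-|\mu|}$. The same holds for $\theta'$ and $\tau'$. Since $|\tau|$ and $|\tau'|$ differ by at most $c$, there is a map intertwining these two normal forms whose kernel has dimension at most $c$. Composing it with the two conjugations gives $\psi$.
\end{proof}

\section{From closure systems to \texorpdfstring{$(k,L)$}{(k,L)}-systems}\label{sec:reduction}

In this section we prove Theorem~\ref{thm:reduction}. Let $\mc M$ be a closure system on $[s]$ with $\alpha(\mc M)>2$, so that $s\ge3$, and write $\nu=\nu_{\mc M}(n)$. Fix an integer $c\ge2$ with $m(c,\mc M)\ge2c^2$. By \eqref{eq:product}, $\nu=O(\sqrt n)$.

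\subsection{The parameters}

Put $t=2s$, $q=t-2$ and $Q=4q$. For $A\seq[s]$ let $\widehat A=\{2i-1,2i:i\in A\}$. For $u\in[t]$ and $S\seq[t]$ define
\begin{gather*}
d_u=Q(4^t+2^{t-u}),\qquad d(S)=\sum_{u\in S}d_u,\qquad \Delta=2d([t]),\\
z=4t\Delta+1,\qquad x_u=z+(t+u)\Delta,\qquad y_u=x_u+d_u,\qquad X=\sum_{u\in[t]}x_u.
\end{gather*}
Set $k=z+X+d([t])$ and $L=\{0\}\cup L_1\cup L_2\cup L_2'$, where
\begin{gather*}
L_1=\{z\}\cup\{x_u,y_u:u\in[t]\},\qquad L_2=\{z+y_u:u\in[t]\},\\
L_2'=\{X+d(\widehat A):A\in\mc M\setminus\{[s]\}\}.
\end{gather*}
These numbers have the following properties.
\begin{enumerate}
\item[(P1)] We have $z<x_1<y_1<\cdots<x_t<y_t<2z$, $\ d_1>\cdots>d_t$, and $z+y_t<2x_1$.
\item[(P2)] The elements of $\{0\},L_1,L_2,L_2',\{k\}$ are congruent to $0,1,2,t,t+1$ modulo $Q$, and to $0,1,2,2,3$ modulo $q$, respectively.
\item[(P3)] If $\ell,\ell'\in L_1$ and $0<\ell'-\ell\le d([t])$, then $(\ell,\ell')=(x_u,y_u)$ for some $u$.
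\item[(P4)] If $d_{u_1}+\cdots+d_{u_j}=d(S)$, then $u_1,\ldots,u_j$ are distinct and form the set $S$.
\end{enumerate}
Only (P4) needs an argument. After division by $Q$, the right side is less than $(|S|+1)4^t$, so $j\le|S|$. The remainders modulo $4^t$ on both sides are then the sums of the terms $2^{t-u}$. Hence $j=|S|$ and these sums are equal. A number with $|S|$ binary ones is a sum of $|S|$ powers of two in only one way.

\subsection{The lower bound}

Let $n$ be large. Take an $\mc M$-system $\mc G\seq[\nu]^s$ with $|\mc G|=n$, and a prime $p\ge t$ with $n/\nu\le p\le2n/\nu$. The ground set consists of disjoint blocks:
\begin{itemize}
\item one of size $z$ for each $G\in\mc G$;
\item one of size $x_u$ for each $(u,a)\in[t]\times\F_p$;
\item one of size $d_u$ for each $(u,a,g)\in[t]\times\F_p\times[\nu]$.
\end{itemize}
It has at most $2kn$ elements. For $G\in\mc G$ and an affine function $\phi:\F_p\to\F_p$, take the union of the blocks $G$, $(u,\phi(u))$ and $(u,\phi(u),G_{\lceil u/2\rceil})$ over all $u\in[t]$. This is a $k$-set.

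Compare the sets given by distinct pairs $(G,\phi)$ and $(G',\phi')$. If $\phi=\phi'$, their intersection has size in $L_2'$. Otherwise $\phi(u)=\phi'(u)$ for at most one $u\in[t]$. The size is then $z$ or $z+y_u$ if $G=G'$, and $0$, $x_u$ or $y_u$ if $G\ne G'$. Hence $m(2kn,k,L)\ge np^2\ge n^3/\nu^2$. Since $\nu_{\mc M}$ is nondecreasing, the lower bound follows.

\subsection{The upper bound}

Let $\mc N$ be admissible for $(k,L)$. Define the \emph{level} of a closed set as its size modulo $q$, an element of $\{0,1,2,3\}$. Sets of higher level are larger, and only $[k]$ has level $3$. By Lemma~\ref{lem:mod}(b), the level of any proper closed set can be raised by adding one element and closing. Thus $\rk(\mc N)\le3$. If $\rk(\mc N)\le2$, then $m(n,\mc N)\le n^2=O(n^3/\nu^2)$. In the remaining case $\mc N$ contains a copy of $\mc M$, in the following sense.

\begin{lemma}\label{lem:structure}
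Suppose that $\rk(\mc N)=3$. Then there are a closed set $B_0$, an element $b$, a set $A_0\in\mc M\setminus\{[s]\}$, and elements $e_u$ for $u\in[t]\setminus\widehat A_0$, with the following properties.
\begin{enumerate}
\item[(a)] $\cl(B_0+b)=[k]$.
\item[(b)] For every proper closed set $B\supseteq B_0$ there is $A\in\mc M\setminus\{[s]\}$ such that $\widehat A=\widehat A_0\cup\{u:e_u\in B\}$.
\item[(c)] For $i\notin A_0$, the set $C_i=\cl(e_{2i})\cap B_0$ satisfies $B_0\seq\cl(C_i+e_{2i-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call closed sets with size in $L_1$, $L_2$, $L_2'$ \emph{points}, \emph{short lines} and \emph{long lines}, respectively. Since the rank is $3$, the empty set is closed, every $\cl(v)$ is a point, and no $\cl(v,v')$ equals $[k]$.

\emph{Step 1: cores.} A \emph{core} is a minimal point. Distinct cores are disjoint, so there are at most $k/z<2t+1<Q$ of them. As $y_t<2z$, each point contains exactly one core. The \emph{cluster} of a core $C$ is the set of all $v$ with $C\seq\cl(v)$. The clusters partition $[k]$, and every point lies in the cluster of its core.

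A closed set $B$ meets the cluster of $C$ only if $C\seq B$. In that case the intersection is the union of the points $P$ with $C\seq P\seq B$, and by Lemma~\ref{lem:mod}(a) its size is $1$ modulo $Q$. By (P2), the empty set, a point, a short line, a long line and $[k]$ therefore contain exactly $0$, $1$, $2$, $t$ and $t+1$ cores, respectively.

\emph{Step 2: the set $B_0$.} Call a cluster \emph{trivial} if $|\cl(v)|=z$ for all its elements $v$. Such a cluster equals its core and has size $z$. By (P1),
\begin{equation}\label{eq:short}
\text{of two disjoint points in a short line, at least one has size $z$.}
\end{equation}
Suppose that there is no long line. Then any two elements of different clusters generate a short line, so by \eqref{eq:short} at most one cluster is nontrivial. A short line through two trivial clusters is their union and has size $2z\notin L_2$. This contradiction shows that long lines exist.

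All long lines contain the same $t$ cores, because no closed set contains exactly $t-1$ cores. Their intersection $B_0$ is thus a long line, say of size $X+d(\widehat A_0)$ with $A_0\in\mc M\setminus\{[s]\}$. Call the $t$ clusters meeting $B_0$, and their cores, \emph{inner}. Let $Z$ be the remaining cluster. Any $b\in Z$ satisfies (a).

Since $|B_0|>tz$, some element $v'$ of an inner cluster has $|\cl(v')|>z$. For $v\in Z$, the set $\cl(v,v')$ is proper, contains two cores and is not a long line, so it is a short line. By \eqref{eq:short}, $Z$ is trivial. Hence $Y=[k]\setminus(B_0\cup Z)$ has size $d([t]\setminus\widehat A_0)\le d([t])$.

\emph{Step 3: the elements $e_u$.} Let $P$ be a point meeting $Y$. Then $P\cap B_0$ is a point and $P\setminus B_0\seq Y$. By (P3), there is $u$ with $|P|=y_u$ and $|P\setminus B_0|=d_u$; call $u$ the \emph{type} of $P$. If $P\seq P'$ are points of types $u$ and $u'$, then $y_u\le y_{u'}$ and $d_u\le d_{u'}$. By (P1), this gives $u=u'$ and $P=P'$. So each $v\in Y$ lies in exactly one point, namely $\cl(v)$, and the sets $P\setminus B_0$ partition $Y$.

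By (P4), there is exactly one point $P_u$ of each type $u\notin\widehat A_0$, and there are no points of other types. Choose $e_u\in P_u\setminus B_0$. A proper closed set $B\supseteq B_0$ is a long line, and it is the union of $B_0$ and the points $P_u$ with $e_u\in B$. Comparing sizes and using (P4) gives (b).

\emph{Step 4: proof of (c).} We first show that
\begin{equation}\label{eq:two}
\text{a closed set $S\not\seq B_0$ with two inner cores contains $B_0$.}
\end{equation}
Otherwise $S$ and $S\cap B_0$ are both short lines and $\emptyset\ne S\setminus B_0\seq Y$. Then $0<y_w-y_{w'}\le d([t])$ for some $w,w'$, contrary to (P3).

Let $u=2i-1$ and $S=\cl(C_i+e_u)$. Take $v$ in an inner cluster not containing $e_u$. By \eqref{eq:two}, the proper closed set $\cl(e_u,v)$ contains $B_0$. It is therefore a long line containing $S$, so all cores in $S$ are inner. If $S$ were a point, it would equal $P_u$, which is impossible since $|C_i|=x_{u+1}>y_u$. So $S$ has two inner cores, and \eqref{eq:two} gives (c).
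\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $\rk(\mc N)=3$ and let $\mc F\seq[n]^k$ be an $\mc N$-system. For $w\in\pi_{B_0}(\mc F)$ let $\mc F[w]$ be the fibre over $w$. By (a), $|\mc F[w]|\le n$. By (b), for $i\notin A_0$ the coordinates $e_{2i-1}$ and $e_{2i}$ induce the same partition of $\mc F[w]$. Let $h_i(w)$ be its number of parts, and put $h(w)=\max_ih_i(w)$. Record, for a vector of $\mc F[w]$, its part for each $i\notin A_0$ and a constant for each $i\in A_0$. By (b), this map is injective and its image is an $\mc M$-system. Hence
\[
|\mc F[w]|\le\min\{n,\ m(h(w),\mc M)\}.
\]

Fix $i$ and a real $x>0$, and consider those $w$ with $h_i(w)\ge x$. The coordinate $e_{2i}$ determines $\pi_{C_i}$, so these $w$ have at most $n/x$ different projections to $C_i$. By (c), the fibres over different $w$ with the same projection use disjoint sets of values of $e_{2i-1}$. So each projection occurs at most $n/x$ times. Thus at most $s(n/x)^2$ fibres have $h(w)\ge x$.

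The fibres with $h(w)\ge\nu$ contribute at most $sn^3/\nu^2$ vectors. If $\nu c^{-j-1}\le h(w)<\nu c^{-j}$ with $j\ge0$, then \eqref{eq:product} gives
\[
(2c^2)^j\,m(h(w),\mc M)\le m(c^jh(w),\mc M)<n.
\]
These fibres contribute at most $sc^22^{-j}n^3/\nu^2$ vectors. Summing over $j$ gives $|\mc F|=O(n^3/\nu^2)$, and Theorem~\ref{thm:furedi} completes the upper bound.

Finally, $\nu=n^{1/\alpha(\mc M)+o(1)}$. So $\alpha(k,L)=3-2/\alpha(\mc M)>2$, which forces $\rk(k,L)=3$.
\end{proof}

\section{Two operations on exponents}\label{sec:operations}

Call $\alpha$ \emph{realizable} if $m(n,k,L)=\Theta(n^\alpha)$ for some pair $(k,L)$. In this section we fix such a pair with $\alpha>1$, and write $2L=\{2\ell:\ell\in L\}$. Lemma~\ref{lem:half} and Proposition~\ref{prop:operations}(a) are variants of~\cite[Lemmas 2 and 5]{Tok}.

\begin{lemma}\label{lem:half}
Let $\ell_0\in L$, and let $\mc K$ be a closure system on a set $Y$ of size $2(k-\ell_0)$ whose proper members have sizes of the form $2(\ell-\ell_0)$ with $\ell\in L$. Then $m(h,\mc K)=O(h^\alpha)$.
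\end{lemma}
\begin{proof}
Group the elements of $Y$ according to their closures. The class of $v$ is $\cl(v)$ with all its proper closed subsets removed, so it has even size by Lemma~\ref{lem:mod}(a). Every closed set is a union of classes. Keep half of the coordinates in each class, regard a vector $F$ as the set of pairs $(v,F_v)$, and add $\ell_0$ common elements to all these sets. This turns a $\mc K$-system in $[h]^Y$ into a $(k,L)$-system of the same size on at most $kh$ elements.
\end{proof}

\begin{proposition}\label{prop:operations}
The numbers {\rm(a)} $\alpha+1$ and {\rm(b)} $2-1/\alpha$ are realizable.
\end{proposition}
\begin{proof}
(a) Put $z=4k+1$, $k'=z+2k$ and $L'=2L\cup\{2k\}\cup(z+2L)$. For the lower bound, double every element of a largest $(k,L)$-system on $[n]$, and extend each member in $n$ ways by one of $n$ new disjoint blocks of size $z$.

Let $\mc N$ be admissible for $(k',L')$, and call a closed set \emph{heavy} if its size is at least $z$. Two heavy sets share more than $2k$ elements, so their intersection is heavy. Let $B_0$ be the smallest heavy set. Its size is odd and its proper closed subsets have even size, so $B_0=\cl(v)$ for some $v$ by Lemma~\ref{lem:mod}(a). An $\mc N$-system thus has at most $n$ fibres over $B_0$. If $B_0=[k']$, they are singletons. Otherwise each has size $O(n^\alpha)$, by Lemma~\ref{lem:half} applied to $\{B\setminus B_0:B_0\seq B\in\mc N\}$. Now apply Theorem~\ref{thm:furedi}.

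(b) Put $z=2k+1$, $k'=4z+2k$ and $L'=\{0,z\}\cup(3z+2L)$. Take a $(k,L)$-system $\mc G$ of size $\Theta(n)$ on $\lceil n^{1/\alpha}\rceil$ elements, and a set $R$ of size $\lceil n^{1-1/\alpha}\rceil$. Use a block of size $z$ for each $G\in\mc G$, one of size $3z$ for each $a\in R$, and one of size $2$ for each pair $(a,g)$ with $g$ in the ground set of $\mc G$. For each $(a,G)$ take the union of the blocks $G$, $a$ and $(a,g)$ with $g\in G$. This is a $(k',L')$-system of size $\Theta(n^{2-1/\alpha})$ on $O(n)$ elements.

Let $\mc N$ be admissible for $(k',L')$. We may assume that no $\cl(v)$ equals $[k']$, since otherwise $m(n,\mc N)\le n$. Now call a closed set heavy if its size is at least $3z$. Two heavy sets share more than $z$ elements, so again there is a smallest heavy set $B_0$. A closed set of size $z$ is contained in, or disjoint from, any other closed set. If $B_0=[k']$, such sets would partition $[k']$, but $z\nmid k'$. So $|B_0|=3z+2\ell_0$ with $\ell_0\in L$.

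Proper heavy sets have odd size and $k'$ is even. By Lemma~\ref{lem:mod}(b), there is $b$ with $\cl(B_0+b)=[k']$. The set $Z=\cl(b)$ is not heavy, so it has size $z$ and is disjoint from all proper heavy sets. The set $Y=[k']\setminus(B_0\cup Z)$ has size $2(k-\ell_0)<z$, so it contains no closed set of size $z$. Hence $\cl(v)$ is heavy for every $v\in Y$.

Let $\mc F\seq[n]^{k'}$ be an $\mc N$-system. For a fibre $\mc F[w]$ over $B_0$, let $h(w)$ be the largest number of values that a coordinate in $Y$ takes on it. Each such coordinate determines $w$, so $\sum_wh(w)\le|Y|n$. The coordinate $b$ is injective on a fibre, and so is $\pi_Y$. Lemma~\ref{lem:half}, applied to $\{B\cap Y:B_0\seq B\in\mc N\}$, gives
\[
|\mc F[w]|\le\min\{n,\ O(h(w)^\alpha)\}=O\big(n^{1-1/\alpha}h(w)\big).
\]
Summing over $w$ and applying Theorem~\ref{thm:furedi} completes the proof.
\end{proof}

\section{Upper bound via Markov chains}\label{sec:upper}

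It is convenient to give different coordinates alphabets of different sizes. We return to a common alphabet in Section~\ref{sec:algebraic}.

\begin{definition}
A \emph{scheme} consists of a finite set $U$, a list of rules on $U$, and a list of \emph{capped} sets $A\seq U$ that cover $U$, each with a positive rational \emph{cap} $c_A$. For $\lambda,\eta\ge0$, a random vector indexed by $U$ is \emph{$(\lambda,\eta)$-feasible} if it obeys the rules and $H(A)\le c_A\lambda+\eta$ for every capped set $A$.
\end{definition}

In this section and the next, $\gamma\in(0,1/2)$ is an algebraic number of degree $e\ge2$ whose other conjugates $\gamma_2,\ldots,\gamma_e$ have modulus at least $2$. Let $f(\zeta)=\sum_{i=0}^ea_i\zeta^i\in\Z[\zeta]$ be its minimal polynomial, and put $p=\sum_i|a_i|$. Partition the cyclic group $\Z_p$ into sets $I_0,\ldots,I_e$ with $|I_i|=|a_i|$.

We define a scheme $\mc S_\gamma$. Let $\mc R=\Z_p\times\{1,-1\}$ and $\Sigma=(\Z_p\times\{0,\ldots,e\})\sqcup\mc R$. The set $U$ consists of coordinates $x_\sigma,y_\sigma$ for $\sigma\in\Sigma$, coordinates $z_\rho$ for $\rho\in\mc R$, and two \emph{keys} $\kappa,\kappa'$. Put
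\[
X=\{x_\sigma\}_{\sigma\in\Sigma},\quad Y=\{y_\sigma\}_{\sigma\in\Sigma},\quad V_I=\{x_{l,0}\}_{l\in I},\quad V=V_{\Z_p},\quad W=\{x_{l,1}\}_{l\in\Z_p}.
\]
For $\rho=(h,\varepsilon)\in\mc R$ put
\begin{gather*}
T_\rho=\bigcup_{\varepsilon a_i>0}(I_i+h),\\
P_\rho=\{x_{l,i}:\varepsilon a_i>0,\ l\in I_i+h\},\qquad Q_\rho=\{x_{l,i}:\varepsilon a_i<0,\ l\in I_i+h\}.
\end{gather*}
Since $f$ has a positive root, $0<|T_\rho|<p$. The rules, for all values of the indices, are:
\begin{enumerate}
\item[(R1)] $X+\kappa\to U$,\quad $Y+\kappa'\to U$,\quad $V\to X$;
\item[(R2)] $\{\kappa',x_\sigma\}\leftrightarrow\{\kappa',y_\sigma\}$;
\item[(R3)] $x_{l,0}\to x_{l,1}$,\quad $\{\kappa,x_{l,i+1}\}\leftrightarrow\{\kappa,y_{l,i}\}$ for $i<e$,\quad $\{\kappa,x_\rho\}\to y_\rho$;
\item[(R4)] $Q_\rho+x_\rho\to P_\rho$,\quad $V_{T_\rho}\cup\{x_\rho,z_\rho\}\to V$.
\end{enumerate}
The set $U$ has cap $2$. The sets $X,Y,\{\kappa\},\{\kappa'\}$ have cap $1$. For $a_i\ne0$, each $V_{I_i+h}$ has cap $|a_i|/p$. Each $\{x_\rho,z_\rho\}$ has cap $1-|T_\rho|/p$.

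In the intended solution, $x_{l,i}$ is the image of a vector $s_l$ under the $i$th power of an operator, and $x_\rho$ certifies that $P_\rho$ is no larger than $Q_\rho$. It will be essential that the constant below does not depend on $p$.

\begin{theorem}\label{thm:inequality}
There is $C=C(e)\ge1$ such that every $(\lambda,\eta)$-feasible vector for $\mc S_\gamma$ with $H(U)\ge2\lambda-\eta$ satisfies
\[
H(W)\ge\gamma\lambda-C\eta.
\]
\end{theorem}
\begin{proof}
All implied constants in this proof depend only on $e$.

\emph{Step 1: the chain.} Construct copies $\omega_0,\omega_0',\omega_1,\omega_1',\ldots$ of the given vector as follows. The copy $\omega_j'$ has the same $Y$-part as $\omega_j$, and given this part it is independent of the earlier copies. The copy $\omega_{j+1}$ has the same $X$-part as $\omega_j'$, and given this part it is independent of the earlier copies. A superscript $j$ denotes coordinates of $\omega_j$. Let $K_J$ be the tuple consisting of the key $\kappa$ of $\omega_j$ and the key $\kappa'$ of $\omega_j'$, for all $j<J$.

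Let $J\ge1$. The first $2J$ copies have joint entropy at least $2J(2\lambda-\eta)-(2J-1)(\lambda+\eta)$. By (R1), they are determined by $X^0$ and $K_J$. Since $H(K_J)\le2J(\lambda+\eta)$ and $H(X^0)\le\lambda+\eta$, we get
\begin{equation}\label{eq:keys}
H(X^0\mid K_J)\ge\lambda-(6J-1)\eta,\qquad I(X^0;K_J)\le6J\eta.
\end{equation}
Given $K_J$, rules (R2) and (R3) show that $x^j_{l,i+1}$ and $x^{j+1}_{l,i}$ determine each other for $j<J$ and $i<e$. Thus, given $K_J$:
\begin{enumerate}
\item[(i)] $x^j_{l,i}$ and $x^{j+i}_{l,0}$ determine each other whenever $j+i\le J$;
\item[(ii)] $x^0_{l,0}$ determines $x^m_{l,0}$, and $x^0_\rho$ determines $x^m_\rho$, whenever $m\le J$.
\end{enumerate}

Define $r_m=H(V^m\mid K_m)$. Then $0\le r_m\le\lambda+\eta$. By (R1) and (i),
\begin{equation}\label{eq:initial}
r_0=H(X)\ge H(U)-H(\kappa)\ge\lambda-2\eta,\qquad r_1\le H(W).
\end{equation}

\emph{Step 2: the recurrence.} Fix $j\ge0$, put $J=j+e$, and write $\tH$ for entropy conditioned on $K_J$. Let $m\le J$. As $V^m$ is a function of $X^0$ and $K_m$,
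\[
0\le r_m-\tH(V^m)\le I(X^0;K_J\mid K_m)\le6J\eta.
\]
For $h\in\Z_p$, the variables $V^0_{I_i+h}$, $0\le i\le e$, together determine $X^0$, and their caps add up to $1$. By \eqref{eq:corr}, \eqref{eq:keys} and (ii),
\[
\sum_{i}\tH(V^m_{I_i+h})\le\tH(V^m)+O(J\eta).
\]
On the other hand, by Shearer's inequality, the average of $\tH(V^m_{I_i+h})$ over $h$ is at least $(|a_i|/p)\tH(V^m)$. These lower bounds add up to $\tH(V^m)$, so each of them is nearly tight:
\begin{equation}\label{eq:average}
\frac1p\sum_{h\in\Z_p}\tH(V^m_{I_i+h})=\frac{|a_i|}{p}\,r_m+O(J\eta).
\end{equation}

Now let $\rho=(h,\varepsilon)$. By (R4) and (R1), the variables $V^0_{I_i+h}$ with $\varepsilon a_i>0$ and the pair $(x^0_\rho,z^0_\rho)$ together determine $X^0$. Their caps again add up to $1$. By (ii), given $K_J$ they determine $V^{j+i}_{I_i+h}$ and $x^j_\rho$, respectively. Using \eqref{eq:corr}, \eqref{eq:keys} and (i), and then (R4) and (i), we obtain
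\begin{align*}
\sum_{\varepsilon a_i>0}\tH(V^{j+i}_{I_i+h})+\tH(x^j_\rho)
&\le\tH(P^j_\rho,x^j_\rho)+O(J\eta)\\
&\le\tH(Q^j_\rho)+\tH(x^j_\rho)+O(J\eta)\\
&\le\sum_{\varepsilon a_i<0}\tH(V^{j+i}_{I_i+h})+\tH(x^j_\rho)+O(J\eta).
\end{align*}
Average over $h$ and apply \eqref{eq:average}. The two choices of $\varepsilon$ give
\begin{equation}\label{eq:recurrence}
\Big|\sum_{i=0}^ea_ir_{j+i}\Big|=O\big(p(j+1)\eta\big)\qquad\text{for all }j\ge0.
\end{equation}

\emph{Step 3: summation.} Write $f(\zeta)=a(\gamma-\zeta)g(\zeta)$ with $g(\zeta)=\prod_{i=2}^e(1-\zeta/\gamma_i)$. Then $p\le2^e|a|$. The coefficients of $1/g(\zeta)=\sum_jb_j\zeta^j$ satisfy $|b_j|\le\binom{j+e-2}{e-2}2^{-j}$. Since $(r_m)$ is bounded and $f/g=a(\gamma-\zeta)$, we have the absolutely convergent identity
\[
\sum_{j\ge0}b_j\sum_{i=0}^ea_ir_{j+i}=a(\gamma r_0-r_1).
\]
By \eqref{eq:recurrence}, $|\gamma r_0-r_1|=O(\eta)$. The theorem now follows from \eqref{eq:initial}.
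\end{proof}

\section{Lower bound via nilpotent operators}\label{sec:lower}

Theorem~\ref{thm:inequality} is tight up to an additive constant.

\begin{theorem}\label{thm:construction}
For every integer $d\ge1$ there is a family $\mc F$ obeying the rules of $\mc S_\gamma$ such that
\[
|\mc F|\ge2^{2pd-O_\gamma(1)},\qquad|\pi_W(\mc F)|\le2^{\gamma pd},\qquad|\pi_A(\mc F)|\le2^{c_Apd}\ \text{ for every capped set }A.
\]
\end{theorem}
\begin{proof}
Put $n_j=\lfloor\gamma^jd\rfloor$. As $\gamma<1/2$, we have $n_{j-1}\ge2n_j$. Let $\theta$ be a nilpotent operator on $M=\F_2^d$ with $n_{j-1}-2n_j+n_{j+1}$ Jordan blocks of size $j$ for each $j\ge1$. Then $\rk\theta^j=n_j$. We let $\theta$ act componentwise on direct sums.

For $s\in M^{\Z_p}$ put $x_{l,i}(s)=\theta^is_l$. For $\rho=(h,\varepsilon)$, the tuples $P_\rho(s)$ and $Q_\rho(s)$ range over the spaces
\[
\bigoplus_{\varepsilon a_i>0}(\theta^iM)^{|a_i|}\qquad\text{and}\qquad\bigoplus_{\varepsilon a_i<0}(\theta^iM)^{|a_i|}.
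\]
The ranks of $\theta^j$ on these spaces differ by $|\sum_ia_in_{j+i}|\le p$, because $f(\gamma)=0$. Let $\psi_\rho$ be the map from the first space to the second given by Lemma~\ref{lem:nilpotent}, and put
\[
x_\rho(s)=Q_\rho(s)-\psi_\rho P_\rho(s).
\]
The tuple $Q_\rho(s)$ is a linear function of $(s_l)_{l\notin T_\rho}$. Let $z_\rho(s)$ be a fixed linear projection of $(s_l)_{l\notin T_\rho}$ onto the kernel of this function. Then $Q_\rho(s)$ and $z_\rho(s)$ determine $(s_l)_{l\notin T_\rho}$. Also, the pair $(x_\rho(s),z_\rho(s))$ ranges over a space of dimension at most $(p-|T_\rho|)d$.

Let $S$ be the set of all $s$ such that, for every $\rho$, the vector $P_\rho(s)$ lies both in $\ker(\psi_\rho\theta-\theta\psi_\rho)$ and in a fixed complement of $\ker\psi_\rho$. This is a subspace of codimension at most $18p^2$. For each $(s,s')\in S\times M^{\Z_p}$, include in $\mc F$ the vector
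\[
x_\sigma=x_\sigma(s),\quad z_\rho=z_\rho(s),\quad y_\sigma=x_\sigma(s'),\quad\kappa=s'-\theta s,\quad\kappa'=s'-s.
\]
The three size bounds are immediate. Rule (R1) holds because $V$ gives $s$, $Y$ gives $s'$, and a key then gives the other vector. For $s\in S$ we have $x_\rho(\theta s)=\theta x_\rho(s)$. So (R2) and (R3) follow from
\[
y_\sigma=x_\sigma+x_\sigma(\kappa'),\qquad y_{l,i}=x_{l,i+1}+x_{l,i}(\kappa),\qquad y_\rho=\theta x_\rho+x_\rho(\kappa).
\]
For (R4), note that $Q_\rho$ and $x_\rho$ give $\psi_\rho P_\rho(s)$, which determines $P_\rho(s)$ for $s\in S$. Finally, $V_{T_\rho}$ gives $P_\rho$, then $x_\rho$ gives $Q_\rho$, and then $z_\rho$ gives the rest of $s$.
\end{proof}

\section{Algebraic exponents}\label{sec:algebraic}

\begin{definition}
A scheme on $U$ has \emph{value} $\xi\ge0$ and \emph{slope} $\Lambda\ge1$ if the following hold.
\begin{enumerate}
\item[(V1)] For all $\lambda,\eta\ge0$, every $(\lambda,\eta)$-feasible vector has $H(U)\le\xi\lambda+\Lambda\eta$.
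\item[(V2)] For every $\lambda>0$ there is a family $\mc F$ obeying the rules with $|\mc F|=\Omega(2^{\xi\lambda})$ and $|\pi_A(\mc F)|=O(2^{c_A\lambda})$ for every capped set $A$.
\end{enumerate}
\end{definition}

Multiplying all caps by a positive rational number multiplies the value by that number and preserves the slope.

\begin{lemma}\label{lem:value}
Let $\gamma$ and $C=C(e)$ be as in Section~\ref{sec:upper}, and let $D\ge C$ be an integer. There is a scheme of value $3-\gamma/D$ and slope $2+C/D$ in which all caps are at most $2$.
\end{lemma}
\begin{proof}
Add to $\mc S_\gamma$ coordinates $w_0,w_1,\ldots,w_D$ and the rules $W\leftrightarrow\{w_1,\ldots,w_D\}$. Give each set $\{w_0,w_i\}$, $1\le i\le D$, the cap $1$.

Take a $(\lambda,\eta)$-feasible vector, and write $H(U)=2\lambda-\delta$ for the entropy of the old coordinates. Then $\delta\ge-\eta$. Theorem~\ref{thm:inequality}, with $\delta+2\eta$ in place of $\eta$, gives $H(W)\ge\gamma\lambda-C(\delta+2\eta)$. Some $i\ge1$ has $H(w_i)\ge H(W)/D$, and hence
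\[
H(w_0\mid U)\le H(w_0\mid w_i)\le\lambda+\eta-H(W)/D.
\]
So the total entropy is at most
\[
\Big(3-\frac\gamma D\Big)\lambda+\Big(1+\frac{2C}D\Big)\eta-\Big(1-\frac CD\Big)\delta\le\Big(3-\frac\gamma D\Big)\lambda+\Big(2+\frac CD\Big)\eta.
\]
For (V2), apply Theorem~\ref{thm:construction} with $d=\lceil\lambda/p\rceil$. Encode $\pi_W$ injectively by $w_1,\ldots,w_D$, each taking $O(2^{\gamma\lambda/D})$ values. Let $w_0$ range freely over $\lceil2^{(1-\gamma/D)\lambda}\rceil$ values.
\end{proof}

The next lemma removes the caps.

\begin{lemma}\label{lem:caps}
Suppose that a scheme has value $\xi$ and slope $\Lambda$, and that all its caps are less than $1$. Then for every rational $u\ge\Lambda$ there is a closure system $\mc M$ with $m(n,\mc M)=\Theta(n^{u+\xi})$.
\end{lemma}
\begin{proof}
Write $u=a/d$ with integers $a\ge d$ such that every $c_Ad$ is an integer. Add to $U$ a set $E$ of $a$ new coordinates. For each $d$-subset $B\seq E$, add a coordinate $v_B$ with the rules $v_B\leftrightarrow B$. For each capped set $A$ and each $B\seq E$ of size $(1-c_A)d$, add a coordinate $v_{A,B}$ with the rules $v_{A,B}\leftrightarrow A\cup B$. Let $\mc M$ be the closure system defined by the old and the new rules.

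For the lower bound, take the family from (V2) with $\lambda=\log n$. Let each coordinate in $E$ range freely over $\lceil n^{1/d}\rceil$ values, and let $v_B$ and $v_{A,B}$ record the corresponding tuples. This gives $\Omega(n^{u+\xi})$ vectors, and every coordinate takes $O(n)$ values.

For the upper bound, take the uniform distribution on an $\mc M$-system $\mc F$ with alphabet $[n]$. Put $\lambda=H(E)/u$ and $\eta=\log n-\lambda$. By Shearer's inequality, for each $j\le a$ some $j$-subset $B\seq E$ has $H(B)\ge j\lambda/d$. The case $j=d$ shows that $\eta\ge0$. The case $j=(1-c_A)d$ gives
\[
H(A\mid E)\le H(v_{A,B})-H(B)\le\log n-(1-c_A)\lambda=c_A\lambda+\eta.
\]
For each $F\in\mc F$, take an independent copy of the $U$-part of our random vector conditioned on the value $\pi_E(F)$, and concatenate these copies coordinatewise. The resulting vector obeys the rules, and its entropies are $|\mc F|\,H(\,\cdot\mid E)$. It is therefore $(|\mc F|\lambda,|\mc F|\eta)$-feasible, and (V1) gives $H(U\mid E)\le\xi\lambda+\Lambda\eta$. Hence
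\[
\log|\mc F|=H(E)+H(U\mid E)\le(u+\xi)\lambda+\Lambda\eta\le(u+\xi)\log n.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:closure}
For every irrational real algebraic number $\beta>2$ there is a closure system $\mc M$ with $m(n,\mc M)=\Theta(n^\beta)$.
\end{theorem}
\begin{proof}
Let $e$ be the degree of $\beta$ and put $C=C(e)$. Choose an integer $D\ge C$ with $2+C/D<\beta$. Let $N$ be a large integer, and choose a rational $v$ such that $\gamma=N(v-\beta)$ lies in $(0,1/2)$. Then $\gamma$ has degree $e$. For each conjugate $\beta'\ne\beta$, the corresponding conjugate of $\gamma$ has modulus at least $N|\beta-\beta'|-1/2$, which is at least $2$ for large $N$.

Take the scheme of Lemma~\ref{lem:value} and multiply its caps by $D/N$. For large $N$ they become less than $1$. The new value is $3D/N-(v-\beta)$, and the slope is still $2+C/D$. For large $N$ the rational number $u=v-3D/N$ exceeds this slope. Lemma~\ref{lem:caps} gives a closure system with exponent $u+3D/N-(v-\beta)=\beta$.
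\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Rational numbers $\alpha\ge1$ are realizable by~\cite{Frankl}, so let $\alpha>1$ be an irrational algebraic number.

If $2<\alpha<3$, apply Theorem~\ref{thm:closure} with $\beta=2/(3-\alpha)$. The resulting system has $\nu_{\mc M}(n)=\Theta(n^{1/\beta})$, so Theorem~\ref{thm:reduction} gives a pair with $m(n,k,L)=\Theta(n^{3-2/\beta})=\Theta(n^\alpha)$. Proposition~\ref{prop:operations}(a) extends this to all $\alpha>2$.

We finish by induction on $\lfloor1/(\alpha-1)\rfloor$, which is zero exactly when $\alpha>2$. If $\alpha<2$, put $\alpha'=1/(2-\alpha)>1$. Then $1/(\alpha'-1)=1/(\alpha-1)-1$, so $\alpha'$ is realizable. By Proposition~\ref{prop:operations}(b), so is $2-1/\alpha'=\alpha$.
\end{proof}

\begin{corollary}\label{cor:sup}
Every real algebraic number $\alpha\ge1$ is the maximum of a coordinate on a section of the almost entropic cone by finitely many rational linear constraints. Moreover, there are closure systems for which the supremum in \eqref{eq:KT} is not attained.
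\end{corollary}
\begin{proof}
By Theorems~\ref{thm:main} and~\ref{thm:KT}, some closure system $\mc M$ on a set $U$ has $\alpha(\mc M)=\alpha$. By~\cite[Corollary 6.5]{KT}, $\alpha(\mc M)$ is the maximum of $g(U)$ over the almost entropic vectors $g$ with $g(A)\le|A|$ and $g(A)=g(\cl(A))$ for all $A\seq U$. Every ratio in \eqref{eq:KT} is rational, so for irrational $\alpha$ none of them equals the supremum.
\end{proof}

\section{Computability of \texorpdfstring{$\alpha(k,L)$}{alpha(k,L)}}\label{sec:computability}

For a closure system $\mc M$, let $\mc M^+$ consist of all unions of a member of $\mc M$ with a subset of three new coordinates. Then $m(n,\mc M^+)=n^3m(n,\mc M)$, so Theorem~\ref{thm:reduction} applies to $\mc M^+$. It gives a pair of rank three with
\begin{equation}\label{eq:transfer}
\alpha(k,L)=3-\frac{2}{\alpha(\mc M)+3}.
\end{equation}

\begin{corollary}\label{cor:undecidable}
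No algorithm decides, given a pair $(k,L)$ of rank three and a rational number $r$, whether $\alpha(k,L)=r$.
\end{corollary}
\begin{proof}
Let $\mc M$ be the family of flats of a matroid $N$. By~\cite[Corollaries 6.5 and 8.3]{KT}, $N$ is almost entropic if and only if $\alpha(\mc M)=\rk(N)$. By \eqref{eq:transfer}, this holds if and only if $\alpha(k,L)=3-2/(\rk(N)+3)$. Yashfe~\cite{Yashfe} proved that no algorithm decides whether a given finite matroid is almost entropic.
\end{proof}

\section{Discussion and open questions}\label{sec:discussion}

\subsection{The error term}

All pairs in Theorem~\ref{thm:main} satisfy $m(n,k,L)=\Theta(n^{\alpha(k,L)})$. Whether every pair does is an open problem~\cite{FOT,ST}. We do not settle it, but it reduces to rank three.

\begin{corollary}\label{cor:theta}
The following are equivalent:
\begin{enumerate}
\item[(a)] $m(n,\mc M)=\Theta(n^{\alpha(\mc M)})$ for all closure systems;
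\item[(b)] $m(n,k,L)=\Theta(n^{\alpha(k,L)})$ for all pairs;
\item[(c)] $m(n,k,L)=\Theta(n^{\alpha(k,L)})$ for all pairs of rank three.
\end{enumerate}
\end{corollary}
\begin{proof}
Theorem~\ref{thm:furedi} shows that (a) implies (b), which contains (c). Assume (c), take a closure system $\mc M$, and put $\beta=\alpha(\mc M^+)$. By Theorem~\ref{thm:reduction}, $\nu_{\mc M^+}(n)=\Theta(n^{1/\beta})$. Hence $m(x,\mc M^+)=\Theta(x^\beta)$, and dividing by $x^3$ gives (a).
\end{proof}

In particular, to disprove (b) it is enough to find a single closure system that violates (a).

\subsection{The set of exponents}

There are only countably many exponents, so most real numbers do not occur. Our proof uses a linear recurrence and produces only algebraic numbers.

\begin{question}
Is $\alpha(k,L)$ transcendental for some pair $(k,L)$?
\end{question}

The pairs constructed here are very large, whereas all exponents with $k\le12$ are rational (see~\cite{FOT,ST}).

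\begin{question}
What is the least $k$ for which some $\alpha(k,L)$ is irrational?
\end{question}

\end{document}
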